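\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\her}{\operatorname{her}}
\newcommand{\Ped}{\operatorname{Ped}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ca}{$C^*$-algebra}
\newcommand{\N}{\mathcal N}

\begin{document}

\begin{center}
{\bf\LARGE Gleason's Theorem for quasi-states\\[2mm] on $C^*$-algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{8mm}

{\small Abstract. We study the quasi-linearity problem, that is, the Mackey--Gleason problem for \Ca s. Let $A$ be a \Ca{} with no irreducible representation of dimension one or two. We prove that every quasi-state on $A$ is the sum of a positive linear functional and a 2-quasitrace. Neither continuity of the quasi-state nor existence of projections in $A$ is assumed. Consequently, all quasi-states on $A$ are linear if and only if all 2-quasitraces on $A$ are traces. This is the case whenever $A$ is exact. Neither of the two excluded dimensions can be admitted in general. We deduce the same decomposition for probability measures on the projections of algebras of real rank zero. We also show that every quasitrace on a \Ca{} without characters is a 2-quasitrace.}\\

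key words: quasi-state, Gleason's theorem, quasitrace, hereditary subalgebra, quantum logic.

\section{Introduction}

This paper deals with the question whether an expectation functional that is additive on compatible observables must be additive on all observables. A real function $\rho$ on the self-adjoint part of a \Ca{} $A$ is called \emph{quasi-linear} if it is bounded on the unit ball and linear on the self-adjoint part of $C^*(a)$ for every $a=a^*\in A$. It is \emph{positive} if $\rho\ge0$ on $A_+$. We then put $\|\rho\|=\sup\{\rho(a):0\le a\le1\}$, and we call $\rho$ a \emph{quasi-state} if $\|\rho\|=1$. Many authors require linearity on all commutative subalgebras. We use the weaker definition, so our results cover both.

For von Neumann algebras the question was answered by Gleason \cite{Gleason}, Christensen \cite{Chr} and Yeadon \cite{Yeadon}. Bunce and Wright \cite{BW1} later treated signed measures; see also \cite{qmt}.

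\begin{theo}[Gleason--Christensen--Yeadon]\label{GCY}
Let $M$ be a von Neumann algebra without Type $I_2$ direct summand. Every finitely additive probability measure on the projections of $M$ extends to a state.
\end{theo}

The corresponding question for \Ca s goes back to Aarnes \cite{A1,A2} and is known as the quasi-linearity problem. Aarnes obtained positive answers for special algebras under additional assumptions. Bunce and Wright \cite{BW2} proved, for algebras with no quotient $M_2(\mathbb C)$, that a quasi-linear functional is linear precisely when it is uniformly weakly continuous on the unit ball. Hamhalter \cite{HamAW} extended Theorem~\ref{GCY} to homogeneous Type $I$ AW$^*$-algebras. The general case presents two difficulties: there may be no projections, and the definition does not provide even norm continuity.

There are also three possible sources of nonlinear quasi-states. The first is a quotient $M_2(\mathbb C)$. The second is a commutative quotient, for Aarnes \cite{A3} found nonlinear quasi-states on $C([0,1]^2)$. The third consists of the 2-quasitraces. Their linearity is the subject of a question of Kaplansky, which Haagerup \cite{Haag} answered positively for exact algebras. Our main result says that when the first two sources are excluded, only the third one remains.

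\begin{theo}\label{main}
Let $A$ be a \Ca{} with no irreducible representation of dimension one or two. Every positive quasi-linear functional on $A$ is the sum of a positive linear functional and a 2-quasitrace. If $A$ is moreover exact, then every quasi-state on $A$ is linear.
\end{theo}

Every 2-quasitrace is itself a positive quasi-linear functional, so this is a complete description. It settles the problem for all simple exact algebras, including projectionless ones such as $C^*_r(\mathbb F_2)$ and the Jiang--Su algebra. We do not address Kaplansky's question, and positivity is assumed in the theorem.

The plan of the proof resembles that of Hamhalter's work on tripotents \cite{Ham}. There Gleason's theorem is applied on each Peirce 2-subspace separately. This yields a consistent system of linear maps, from which a global map is assembled by means of range tripotents. For a positive element of a \Ca{}, the range tripotent is an open projection in the bidual, and its Peirce 2-subspace meets the algebra in a hereditary subalgebra. We linearise $\rho$, up to a tracial term, on hereditary subalgebras that fit into a $3\times3$ matrix algebra. In \cite{Ham} the assembled map is in general only partially additive. Here the local pieces can be moved by invertible elements, and this forces them to come from one linear functional. A separate argument shows that no mass is missed by the local pieces. It is this last step that fails in the examples of Aarnes.

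Section 2 contains lemmas on right ideals. Section 3 treats $3\times3$ matrices over an arbitrary unital algebra, and Section 4 separates the linear part of a functional from its tracial part. The local functionals are glued together in Section 5. Section 6 deals with functionals that vanish locally. In Section 7 we prove Theorem~\ref{main} and derive its consequences.\\

We now fix the notation. By $\tilde A$ we denote $A$ with a new unit adjoined. The symbols $G=G(A)$ and $U=U(A)$ stand for the identity components of the invertible group and of the unitary group of $\tilde A$. Both groups span $\tilde A$. For $a\in A_+$ and $r>0$ we put
\[ \her(a)=\overline{aAa},\qquad R_r(a)=\overline{(a-r)_+A}. \]
The Pedersen ideal $\Ped(A)$ is the smallest dense ideal of $A$. It contains $f(a)$ whenever $a\ge0$ and $f$ vanishes near $0$ \cite[5.6]{Ped}. Unless stated otherwise, a \emph{linear functional} is bounded and hermitian, and it is identified with its normal extension to the bidual.

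Let $\rho$ be quasi-linear. Two orthogonal positive elements are functions of their difference. Hence
\begin{equation}\label{orth}
\rho(a+b)=\rho(a)+\rho(b)\qquad\text{if }a,b\text{ are self-adjoint and }ab=0.
\end{equation}
If $b,e$ are positive contractions with $eb=b$, then both are functions of $e+b$. Hence
\begin{equation}\label{plateau}
\rho(e)=\rho(b)+\rho(e-b).
\end{equation}
Now let $\rho$ be positive. For $a\in A_+$ let $\mu_a$ be the measure on $(0,\infty)$ representing $\rho$ on $C^*(a)$, and put $d_\rho(a)=\mu_a(0,\infty)$. We have $\rho(a)=\int_0^\infty\mu_a[r,\infty)\,dr$. By \eqref{orth} and \eqref{plateau},
\begin{equation}\label{pack}
\sum_j d_\rho(b_j)\le\mu_a[r,\infty)\qquad\text{for orthogonal positive }b_1,\dots,b_n\in R_r(a).
\end{equation}
No other form of monotonicity is available at the outset.

We call a quasi-linear functional $\tau$ \emph{tracial} if $\tau(xx^*)=\tau(x^*x)$ for all $x$. A \emph{quasitrace} is a positive tracial quasi-linear functional that is linear on commutative subalgebras. A \emph{2-quasitrace} is a quasitrace that extends to a quasitrace on $M_2(A)$. Thus all quasitraces in this paper are bounded.

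We write $a\precsim b$ for Cuntz subequivalence. By \cite{Ror}, $\|a-b\|<\eps$ implies $(a-\eps)_+\precsim b$. Further, if $a\precsim b$ and $\eps>0$, then $(a-\eps)_+=y^*(b-r)_+y$ for some $y$ and some $r>0$. A \emph{dimension function} is a map $d:M_\infty(A)_+\to[0,\infty]$ that vanishes at $0$, is monotone for $\precsim$, is additive on direct sums, and satisfies
\begin{equation}\label{lsc}
d(a)=\sup_{r>0}d((a-r)_+).
\end{equation}
Such a map is lower semicontinuous in norm. We shall use the following results of Blackadar and Handelman \cite[II.2 and II.3]{BH}; see also \cite[Section 2]{BK}.

\begin{theo}\label{BH}
Let $d:A_+\to[0,\infty)$ be bounded, monotone for $\precsim$, additive on orthogonal elements and subadditive, and let it satisfy \eqref{lsc}. Then $d$ extends to a dimension function, and $\tau(a)=\int_0^\infty d((a-r)_+)\,dr$ defines a 2-quasitrace. Every 2-quasitrace is monotone and norm continuous, and it extends to a 2-quasitrace on $\tilde A$.
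\end{theo}

\section{Right ideals and small elements}

We begin with the action of $G$ on closed right ideals.

\begin{lem}\label{near}
Let $x\in A$ and $r>0$. Suppose that a closed right ideal $R$ contains an element $x'$ with $\|x-x'\|<\sqrt r$. Then $tR_r(xx^*)\subset R$ for some $t\in G$.
\end{lem}

\begin{proof}
Let $g(\lambda)=1/\max(\lambda,r)$ and $t=1+(x'-x)x^*g(xx^*)$. Then $\|t-1\|<1$. For $z\in R_r(xx^*)$ we have $tz=x'x^*g(xx^*)z\in R$.
\end{proof}

For $y\in A$ with $y^2=0$ we define a unitary in $U$ by
\[ u_y=(1+y-y^*)(1+y^*y+yy^*)^{-1/2}. \]
It is essential that the constant in the next lemma does not depend on the numbers $r_j$.

\begin{lem}\label{factor}
There is an absolute constant $\eta>0$ with the following property. Let $a\in A_+$ and $0<r_0<r_1<r_2<r_3$. If $t\in1+A$ and $\|t-1\|<\eta$, then
\[ tR_{r_3}(a)\subset \exp(h)\,u_yR_{r_2}(a) \]
for some $h,y\in A$ with $h=-h^*\in R_{r_0}(a)$, $(a-r_1)_+y=0$ and $y^*\in R_{r_2}(a)$.
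\end{lem}

\begin{proof}
Consider the real Banach space of quadruples $(h,y,p,p')$, where $h,y$ are as in the statement, $p\in R_{r_2}(a)$, and $p'\in A$ satisfies $p'R_{r_3}(a)=0$. We use the maximum norm. Note that $y^2=0$. The map
\[ \Psi(h,y,p,p')=\exp(h)\,u_y(1+p)(1+p') \]
has derivative $h+y-y^*+p+p'$ at the origin.

Let $f$ be the piecewise linear function of $a$ that rises from $0$ at $r_0$ to $1$ at $r_1$. Let $g$ be the one that rises from $0$ at $r_2$ to $1$ at $r_3$. For $x\in A$ put $v=fxg$, $y=(1-f)xg$ and
\[ Tx=(v-v^*,\ y,\ v^*+y^*,\ x(1-g)). \]
Then $T$ is a real linear right inverse of the derivative, and $\|T\|\le2$. Hence $x\mapsto\Psi(Tx)-1-x$ has Lipschitz constant at most $1/2$ on a ball of absolute radius. By the contraction principle, the range of $\Psi$ contains a ball in $1+A$ of absolute radius centred at $1$. Finally, $(1+p)(1+p')R_{r_3}(a)\subset R_{r_2}(a)$.
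\end{proof}

\begin{cor}\label{iwasawa}
Let $a\in A_+$, $0<r'<r$ and $t\in G$. Then $tR_r(a)\subset uR_{r'}(a)$ for some $u\in U$.
\end{cor}

\begin{proof}
Up to a scalar, $t$ is a product of finitely many elements of $1+A$ within distance $\eta$ of $1$. This condition is preserved by unitary conjugation. So we can apply Lemma~\ref{factor} to the factors one after another, lowering $r$ slightly each time.
\end{proof}

\begin{df}
Let $C$ be a hereditary subalgebra of $A$. We denote by $S(C)$ the norm closure of $\bigcup_{t\in G}t\,\overline{CA}$, and call its elements \emph{small}. By $I(C)$ we denote the closed ideal generated by $C$.
\end{df}

\begin{lem}\label{small}
Put $S=S(C)$.
\begin{enumerate}
\item If $x\in S$, then $\overline{xA}\subset S$, $Gx\subset S$, and $hx\in S$ for every $h=h^*\in\tilde A$.
\item If $b\in S$ is positive and $r>0$, then $(b-r)_+=xx^*$ for some $t\in G$ and $x\in tC$.
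\item If $R$ is a closed right ideal, then $R\cap S$ spans a dense subspace of $R\cap I(C)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Only the last claim needs an argument, and it follows from $h+i\eps\in G$.

(ii) Since $b^{1/2}\in S$, Lemma~\ref{near} gives $R_r(b)\subset t\,\overline{CA}$ for some $t\in G$. Then $z=t^{-1}(b-r)_+(t^*)^{-1}$ lies in $C_+$. Take $x=tz^{1/2}$.

(iii) The span of $S$ is dense in $I(C)$. For $x\in R\cap I(C)$ we have $x=\lim_n(xx^*)^{1/n}x$, and $(xx^*)^{1/n}S\subset R\cap S$ by (i).
\end{proof}

The following lemma plays the role of the Vitali covering theorem.

\begin{lem}\label{vitali}
Let $C,H$ be hereditary subalgebras of $A$. Let $\nu$ be either a dimension function on $H$, or the function $\nu(b)=\psi(\supp b)$, where $\psi$ is a positive linear functional on $H$ and $\supp b$ is the range projection. Then for every positive $y\in H\cap I(C)$,
\[ \nu(y)\le\sup\sum_j\nu(b_j), \]
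where the supremum is over all finite orthogonal families of positive elements $b_j\in S(C)\cap\her(y)$.
\end{lem}

\begin{proof}
In both cases $\nu$ is norm lower semicontinuous. By Lemma~\ref{small}(iii), applied to $\overline{yA}$, we may therefore assume that $y=\sum_{j=1}^nx_jx_j^*$ with $x_j\in S(C)$. We use induction on $n$, the case $n=1$ being trivial.

Write $y=y_0+x_nx_n^*$. For $\delta>0$ put $f_\delta=\min(y_0/\delta,1)$ and
\[ y_\delta=(y_0-\delta)_+,\qquad b_\delta=(1-f_\delta)x_nx_n^*(1-f_\delta). \]
These are orthogonal elements of $\her(y)$, and $b_\delta$ is small. Moreover, $y_\delta=\sum_{j<n}(gx_j)(gx_j)^*$ for a suitable positive function $g$ of $y_0$. So the induction hypothesis applies to $y_\delta$. Since $\nu(y_\delta)\to\nu(y_0)$, it remains to show that
\[ \nu(y)\le\nu(y_0)+\liminf_{\delta\to0}\nu(b_\delta). \]
For a dimension function this follows from $y\precsim y_0\oplus b_\delta$. In the other case let $p=\supp y_0$ and $b=(1-p)x_nx_n^*(1-p)$. Then $\supp y=p+\supp b$, and $b_\delta\to b$ strongly in $H^{**}$. Hence $\psi(\supp b)\le\liminf\psi(\supp b_\delta)$.
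\end{proof}

\begin{df}
An \emph{$n$-frame} in $A$ is a tuple $(c,k_1,\dots,k_n)$ of elements of $A$ such that
\[ c\ge0,\qquad 0\le k_1\le1,\qquad k_1c=c,\qquad k_i^*k_j=\delta_{ij}k_1^2. \]
The algebras $\her((c-r)_+)$, $r>0$, are called the \emph{corners} of the frame.
\end{df}

Note that $k_j^2=0$ for $j\ge2$. Let $\pi$ be an irreducible representation of dimension at least $n$. By Glimm's lemma (see \cite[Proposition 4.10]{KR}) there is a *-homomorphism $\theta:C_0(0,1]\otimes M_n\to A$ with $\pi\circ\theta\ne0$. Choose functions $0\le f,g\le1$ with $gf=f$ and $\pi\theta(f\otimes e_{11})\neq0$. Then $c=\theta(f\otimes e_{11})$ and $k_j=\theta(g\otimes e_{j1})$ form an $n$-frame with $\pi(c)\ne0$. Consequently, if all irreducible representations of $A$ have dimension at least $n$, then the corners of $n$-frames generate $A$ as a closed ideal.

\section{Matrix algebras}

In this section $B$ is a unital \Ca{} and $\rho$ is a positive quasi-linear functional on $M_3(B)$. A column $x\in B^3$ is a \emph{unit vector} if $x^*x=1$. A \emph{basis} is the triple of columns of a unitary matrix, and $(e_1,e_2,e_3)$ is the standard basis. Since $\rho$ can be composed with an inner automorphism, what is proved for the standard basis holds for every basis. For columns $x,y$ we write
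\[ [x,y]=xy^*+yx^*. \]
If $a^*a+b^*b=1$ and $a=u|a|$ is invertible, then
\begin{equation}\label{complete}
\begin{pmatrix}a&-ub^*\\ b&(1-bb^*)^{1/2}\end{pmatrix}
\end{equation}
is unitary. This allows us to complete unit vectors to bases.

Gleason's theorem enters in the following form.
\begin{itemize}
\item[(G)] If $V\in M_3(B)$ is unitary and $z\in B_+$ is central, then $m\mapsto\rho(zVmV^*)$ is a positive linear functional on $M_3(\mathbb C)$ of norm $\rho(z1)$.
\end{itemize}
Indeed, by \eqref{orth} this function is a measure on the projections and respects spectral decompositions.

The next lemma adapts Christensen's method of isoclinic projections \cite{Chr}.

\begin{lem}\label{iso}
Let $z\in B_+$ be central, and let $w=e_1\alpha+e_2\beta$, where $\|\beta\|<1$ and $\alpha=(1-\beta^*\beta)^{1/2}$. Then
\[ |\rho(zww^*)-\rho(ze_1e_1^*)|\le2\|\beta\|\rho(z1). \]
\end{lem}

\begin{proof}
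Assume $\beta\ne0$. Put $c=(1+\|\beta\|^2)^{-1/2}$, $s=c\|\beta\|$ and $b=c\beta(1+\alpha)^{-1}$. Then $\|b\|<s$. The vector
\[ y=ce_1+e_2b+e_3(s^2-b^*b)^{1/2} \]
is a unit vector with invertible third coordinate, and $e_1^*y=w^*y=c$. Let $v$ be $e_1$ or $w$. By \eqref{complete}, applied twice, the pair $v$, $(y-cv)/s$ extends to a basis. In this basis $v$ and $y$ have scalar coordinates. By (G), $|\rho(zvv^*)-\rho(zyy^*)|\le s\rho(z1)$.
\end{proof}

\begin{lem}\label{comm}
Let $x=e_1a+e_2b$ be a unit vector with $a,b$ invertible. Then
\begin{align}
\rho([x,e_3])&=\rho([e_1a,e_3])+\rho([e_2b,e_3]),\label{split1}\\
\rho(xx^*)&=\rho(e_1aa^*e_1^*)+\rho(e_2bb^*e_2^*)+\rho([e_1a,e_2b]).\label{split2}
\end{align}
\end{lem}

\begin{proof}
Absorbing the unitary parts of $a$ and $b$ into the basis, we may assume that $a,b\ge0$. We may then assume that $B=C^*(1,a)=C(X)$ with $X\subset\mathbb R$. For a unit vector $w$ the algebra $Bww^*$ is generated by one self-adjoint element, so $f\mapsto\rho(fww^*)$ is linear. Together with (G), this gives a linear functional $\ell$ on $M_3(B)$ with $\ell(fm)=\rho(fm)$ for self-adjoint $f\in B$ and $m\in M_3(\mathbb C)$.

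Let $w$ be a unit vector, $f\ge0$ and $\eps>0$. Write $f=\sum f_j$ with $f_j\ge0$, so that on the support of $f_j$ the vector $w$ is within $\eps$ of a constant unit vector $v_j$. When computing $\rho(f_jww^*)$ we may change $w$ outside this support and multiply it by a unitary of $B$. So we may assume that in a constant basis beginning with $v_j$ we have $w=(w_1,w_2,w_3)$, where $w_1>0$ and $w_2,w_3=O(\eps)$ on all of $X$. Apply Lemma~\ref{iso} twice, passing through the normalisation of $(w_1,w_2,0)$. We get
\[ |\rho(f_jww^*)-\ell(f_jv_jv_j^*)|=O(\eps)\rho(f_j1). \]
Summing over $j$ and letting $\eps\to0$, we obtain $\rho(fww^*)=\ell(fww^*)$. By \eqref{orth}, $\rho=\ell$ on all self-adjoint matrices that can be diagonalised by a unitary of $M_3(B)$. All matrices in \eqref{split1} and \eqref{split2} are of this kind.
\end{proof}

\begin{lem}\label{offdiag}
Let $(v_1,v_2,v_3)$ be a basis and $i\ne j$.
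\begin{enumerate}
\item There is a bounded real linear map $g:B\to\mathbb R$ such that $\rho([v_iy,v_j])=g(y)$ for all invertible $y\in B$.
\item The function $z\mapsto\rho(v_izv_i^*)-\rho(v_jzv_j^*)$ is a linear functional on $B$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) It suffices to consider the real homogeneous function $F(y)=\rho([e_1y,e_3])$. We first show that it is continuous on the invertible elements. Let $y=u|y|$ be invertible with $\|y\|<1/2$. Put $\theta=\frac12\arcsin(2|y|)$ and $x_\pm=e_3\cos\theta\pm e_1u\sin\theta$. By \eqref{split2},
\[ 2F(y)=\rho(x_+x_+^*)-\rho(x_-x_-^*). \]
The vectors $x_\pm$ depend continuously on $y$. Complete $x_\pm$ to a basis containing $e_2$. In a suitable ordering of this basis, each nearby unit vector of $e_1B+e_3B$ has the form required in Lemma~\ref{iso}, up to a unitary factor on the right. This proves continuity.

Now let $v$ be unitary, and let $a$ and $a+v$ be invertible. For small $\eps>0$ put $b_\eps=(1-\eps^2aa^*)^{1/2}v$. For either choice of sign, the vectors
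\[ w=e_1\eps a\mp e_2(1-\eps^2a^*a)^{1/2},\qquad w'=e_1b_\eps\pm e_2\eps a^*v \]
form a basis together with $e_3$. By (G),
\[ \rho([\eps^{-1}w+w',e_3])=\eps^{-1}\rho([w,e_3])+\rho([w',e_3]). \]
Each of $w$, $w'$ and $\eps^{-1}w+w'$ is a multiple of a unit vector whose first two coordinates are invertible. We apply \eqref{split1} and add the equations for the two signs. The terms with $e_2$ cancel, and we get $F(a+b_\eps)=F(a)+F(b_\eps)$. In the limit, $F(a+v)=F(a)+F(v)$.

By homogeneity and iteration,
\[ F\Bigl(a+\sum\lambda_ju_j\Bigr)-F(a)=\sum\lambda_jF(u_j) \]
for invertible $a$, unitaries $u_j$ and sufficiently small real $\lambda_j$. Taking $a=1$, we see that $g(\sum\lambda_ju_j)=\sum\lambda_jF(u_j)$ is a well defined bounded real linear map on $B$. Taking $\sum\lambda_ju_j=\eps a$, we get $F(a)=g(a)$.

(ii) With $w_\pm=(v_i\pm v_j)/\sqrt2$ we have $v_izv_i^*-v_jzv_j^*=[w_+z,w_-]$. By (i) and \eqref{orth}, our function agrees with a linear one on the invertible self-adjoint elements. It is quasi-linear, so we can reach all other $z$ by adding scalars.
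\end{proof}

\begin{pr}\label{matrix}
There are a linear functional $\ell$ on $M_3(B)$ and a tracial quasi-linear functional $\tau$ on $B$, neither of them necessarily positive, such that
\[ \rho(xx^*)=\ell(xx^*)+\tau(x^*x) \]
for every $x\in B^3$ with at least one zero coordinate.
\end{pr}

\begin{proof}
Put $\varphi(z)=\rho(e_1ze_1^*)$. Lemma~\ref{offdiag}(ii), applied to the bases $(e_1u,e_2,e_3)$, shows that $\varphi\circ\operatorname{Ad}u-\varphi$ is linear for each unitary $u\in B$. So the unitary group acts on $\varphi+B^*$ by affine isometries with bounded orbits. By Bader, Gelander and Monod \cite{BGM}, every such action on the predual of a von Neumann algebra has a fixed point. Taking its real part, we obtain a unitarily invariant quasi-linear $\tau$ such that $\varphi-\tau$ is linear. In particular, $\tau(aa^*)=\tau(a^*a)$ for invertible $a$.

By Lemma~\ref{offdiag} we can define $\ell$, entry by entry, so that $\delta=\rho-\ell$ has the following property. For a unit vector $v$ put
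\[ \lambda_v(z)=\delta(vzv^*)-\tau(z). \]
Call a basis $(v_1,v_2,v_3)$ \emph{good} if all $\lambda_{v_i}$ vanish and $\delta([v_iy,v_j])=0$ for $i\ne j$ and invertible $y$. The property is that the standard basis is good. We shall show that goodness propagates.

Call a vector \emph{planar} if one of its coordinates is zero and the other two are invertible. Let $v$ be a planar unit vector, say with third coordinate zero. By \eqref{split1}, $\delta([vy,e_3])=0$ for all unitary $y$. Lemma~\ref{offdiag}(i) then gives
\begin{equation}\label{cross}
\delta([vy,e_3])=0\qquad\text{for all invertible }y.
\end{equation}
By Lemma~\ref{offdiag}(ii), $\lambda_v$ is linear. Its norm is bounded by a constant $K$ independent of $v$. By \eqref{split2}, $\lambda_v(1)=0$.

We claim that $\lambda_v=0$. Every planar vector has the form $x=v|x|$ with $v$ a planar unit vector. Put
\[ q(x)=\delta(xx^*)-\tau(x^*x)=\lambda_v(x^*x). \]
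It suffices to show that $q=0$. Let $x=(x_1,x_2,0)$ be planar. For large $N$ put $x_3=(N-x^*x)^{1/2}$ and $w=N^{-1/2}(x_1,x_2,x_3)$. We evaluate $\delta(ww^*)$ by \eqref{split2} and \eqref{cross}, splitting off first the third coordinate and then the second one. This gives
\[ q(x_1,x_2,0)=N\lambda_w(1)=q(x_1,0,x_3). \]
Write $(x_1,0,x_3)=v(N-x_2^*x_2)^{1/2}$. Since $\lambda_v(1)=0$, we get
\begin{equation}\label{boot}
q(x_1,x_2,0)=-\lambda_v(x_2^*x_2)=-q(v|x_2|).
\end{equation}
The first equality shows that $|q(x_1,x_2,0)|\le K\|x_2\|^2$. By symmetry, the same bound holds for every planar vector and each of its nonzero coordinates. The first coordinate of the planar vector $v|x_2|$ tends to zero as $N\to\infty$. So \eqref{boot} proves the claim.

Let $v,v'\in e_1B+e_2B$ be the columns of a unitary $2\times2$ matrix close to the scalar rotation by $\pi/6$ or $-\pi/6$. Then $v$, $v'$ and $w_\pm=(\zeta v\pm v')/\sqrt2$, where $\zeta\in\{1,i\}$, are planar. For self-adjoint $z$ we have
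\[ \delta([v\zeta z,v'])=\lambda_{w_+}(z)-\lambda_{w_-}(z)=0. \]
Together with Lemma~\ref{offdiag}(i) and \eqref{cross}, this shows that $(v,v',e_3)$ is good. The same argument applies to any good basis and any pair of its vectors. These changes of basis include their inverses. They generate $U_0$, the identity component of the unitary group of $M_3(B)$, because the Lie algebras of the three $2\times2$ blocks span the Lie algebra of $U_0$. So the columns of every $V\in U_0$ form a good basis.

Finally, let $x=(x_1,x_2,0)$ be arbitrary and let $f\in C_c(0,\infty)$ be real. Choose $g\in C_c(0,\infty)$ with $\lambda^{1/2}g(\lambda)=\pi/2$ on the support of $f$, and put $Y=xg(x^*x)e_3^*$. The unitary $\exp(Y-Y^*)$ conjugates $e_3f(x^*x)e_3^*$ to $f(xx^*)$. Hence $\delta(f(xx^*))=\tau(f(x^*x))$. Both sides are bounded and linear in $f$, so $\delta(xx^*)=\tau(x^*x)$. The other positions of the zero are treated in the same way. The case $x=e_1y$ shows that $\tau$ is tracial.
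\end{proof}

\section{Linear and tracial parts}

We now show that the two parts of a positive functional can be chosen positive. A positive quasi-linear functional $\tau$ will be called \emph{singular} if every linear functional $\lambda$ with $\lambda+\tau\ge0$ is positive.

\begin{pr}\label{parts}
Let $\varphi$ be a positive quasi-linear functional on a \Ca{} $D$. Suppose that $\varphi-\ell$ is tracial for some linear functional $\ell$. Then $\varphi=\omega+\tau$, where $\omega$ is positive and linear, and $\tau$ is positive, tracial and singular.
\end{pr}

\begin{proof}
All limits are taken in the $\sigma$-strong$^*$ topology of $D^{**}$. For a projection $p\in D^{**}$ put
\[ m(p)=\liminf_{a\to p}\varphi(a), \]
where $a$ runs over the positive contractions of $D$. This makes sense by Kaplansky's density theorem, and $m$ is lower semicontinuous.

Let $p,q$ be orthogonal projections. We show that $m(p+q)=m(p)+m(q)$. Fix $0<s<1$ and put $g(\lambda)=(\lambda-s)_+/(1-s)$. By \eqref{pack}, $\varphi(b)\le\varphi(a)/s$ for every positive contraction $b\in R_s(a)$.

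Take positive contractions $a\to p+q$ with $\varphi(a)\to m(p+q)$, and self-adjoint contractions $h\to p-q$. Then $y=g(a)hg(a)$ satisfies $y_+\to p$, $y_-\to q$ and
\[ \varphi(y_+)+\varphi(y_-)=\varphi(|y|)\le\varphi(a)/s. \]
Hence $m(p)+m(q)\le m(p+q)/s$.

Conversely, take $a\to p$ and $b\to q$ realising $m(p)$ and $m(q)$. Put $x=g(a)(a-b)_+$ and $y=g(b)(a-b)_-$. Then $x\to p$ and $y\to q$, and $x^*x$ is orthogonal to $y^*y$. Since $\varphi-\ell$ is tracial,
\[ \varphi(x^*x+y^*y)=\varphi(xx^*)+\varphi(yy^*)+o(1)\le(\varphi(a)+\varphi(b))/s+o(1). \]
Hence $m(p+q)\le(m(p)+m(q))/s$. Letting $s\to1$, we obtain additivity. By lower semicontinuity, $m$ is completely additive.

The function $m-\ell$ is lower semicontinuous and invariant under the unitaries of $\tilde D$. By density, it is invariant under all unitaries of $D^{**}$. On the Type $I_2$ summand it is therefore given by a linear functional of the centre-valued trace. On the complementary summand we apply Theorem~\ref{GCY} to $m$. Thus $m$ extends to a positive normal functional $\omega$. The linear functional $\omega-\ell$ is unitarily invariant, so $\tau=\varphi-\omega$ is tracial.

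For $a\in D_+$ and $r>0$, approximating by functions of $a$ gives $\omega(\chi_{(r,\infty)}(a))\le\mu_a(r,\infty)$, where $\mu_a$ refers to $\varphi$. Hence $\tau\ge0$. Finally, $\liminf_{a\to p}\tau(a)=0$ for every projection $p$. So if $\lambda+\tau\ge0$, then $\lambda(p)\ge0$ for all $p$.
\end{proof}

\section{Consistent systems of linear functionals}

Let $\rho$ be a positive quasi-linear functional on a \Ca{} $A$. We fix a 3-frame $(c,k_1,k_2,k_3)$ and $r>0$, and put
\[ D=\her(c),\qquad C=\her((c-r)_+),\qquad E=\overline{AC},\qquad I=I(C). \]
Note that $E^*E\subset C$ and that $k_1$ acts as a unit on $D$. The first lemma provides the system of local functionals.

\begin{lem}\label{local}
There is a positive tracial quasi-linear functional $\tau$ on $D$ such that the function
\[ q(x)=\rho(xx^*)-\tau(x^*x),\qquad x\in E, \]
has the following properties for every $t\in G$.
\begin{enumerate}
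\item There is a linear functional $\ell_t$ on $A$ such that $q(x)=\ell_t(xx^*)$ for all $x\in t(C+k_2C)$.
\item $0\le q(x)\le\rho(xx^*)$ for all $x\in tC$.
\end{enumerate}
\end{lem}

\begin{proof}
Define a positive linear map $\Phi:M_3(\tilde D)\to A$ by $\Phi([b_{ij}])=\sum k_ib_{ij}k_j^*$. Then $\Phi(X)\Phi(Y)=\Phi(1)\Phi(XY)$, and $\Phi(1)$ acts as a unit on $\Phi(M_3(D))$.

Let $X=X^*\in M_3(\tilde D)$, and let $F$ be the set of eigenvalues of its scalar part. The algebra generated by $\Phi(C^*(1,X))$ is commutative. Its characters have the form $\Phi(f(X))\mapsto\kappa f(\lambda)$, where $0<\kappa\le1$, $\lambda$ is in the spectrum of $X$, and $\lambda\in F$ if $\kappa<1$. So the spectrum of its unitisation embeds in a finite graph. Quasi-states on a compact metrisable space of dimension at most one are linear \cite{A3,Wheeler}. Therefore $\rho\circ\operatorname{Ad}u\circ\Phi$ is a positive quasi-linear functional on $M_3(\tilde D)$ for every $u\in U$. Let $\tau_u$ be the restriction to $D$ of the tracial functional that Proposition~\ref{matrix} provides for it. For $l=1,2,3$,
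\begin{equation}\label{legs}
z\mapsto\rho(uk_lzk_l^*u^*)-\tau_u(z)\quad\text{is a linear functional on }D.
\end{equation}

We claim that $\tau_u-\tau_1$ is linear. If $h=-h^*\in A$ and $hk_lc=0$ for some $l$, then $\tau_{u\exp h}-\tau_u$ is linear by \eqref{legs}. Put $p_1=k_1k_1^*$, $p_2=k_2k_2^*$ and $p_3=1-p_1-p_2$. For any skew-adjoint $h$, the element $p_ihp_j+p_jhp_i$ annihilates $k_lc$ when $l\notin\{i,j\}$. So the three spaces of admissible $h$ span the skew-adjoint part of $A$. By the inverse function theorem, their exponentials generate $U$ up to scalars. This proves the claim.

Apply Proposition~\ref{parts} to $\rho|_D$, and let $\tau$ be the resulting singular tracial functional. Each $\tau_u-\tau$ is a linear tracial functional. Let $x=u(k_1z_1+k_2z_2)$ with $z_i\in D$. Then $xx^*=u\Phi([z_iz_j^*])u^*$, the map $\Phi$ is isometric on $M_3(D)$, and
\[ (\tau_u-\tau)(x^*x)=(\tau_u-\tau)(z_1z_1^*+z_2z_2^*). \]
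By Proposition~\ref{matrix}, $q(x)$ is a bounded linear function of $xx^*$ on $u(D+k_2D)$.

Now let $t\in G$. Corollary~\ref{iwasawa}, applied to $c+k_2ck_2^*$, gives $u\in U$ with
\[ t(C+k_2C)\subset u\,\overline{cA+k_2cA}\cap E\subset u(D+k_2D). \]
This proves (i). In the same way, $tC\subset uD$ for some $u\in U$. The linear functional $z\mapsto\rho(uzu^*)-\tau(z)$ on $D$ is positive, because $\tau$ is singular. Its value at $zz^*$ is $q(uz)$. This proves the lower bound in (ii), and the upper bound is clear.
\end{proof}

The pieces $t(C+k_2C)$ overlap sufficiently to determine a single quadratic form.

\begin{lem}\label{form}
There is a bounded hermitian form $\beta$ on $E$ such that $\beta(x,x)=q(x)$ for all $t\in G$ and $x\in tC$, and
\begin{equation}\label{balanced}
\beta(xz,x')=\beta(x,x'z^*),\qquad x,x'\in E,\ z\in C.
\end{equation}
\end{lem}

\begin{proof}
Fix $w\in C_+$ and put $f(y)=q(yw^{1/2})$ for $y\in\tilde A$. Let $t_0\in G$, let $y$ be close to $t_0$, and let $y'$ be close to $t_0k_2$. Then
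\[ t=t_0+(y-t_0)k_1+(y'-t_0k_2)k_2^* \]
belongs to $G$, and $tz=yz$, $tk_2z=y'z$ for $z\in C$. By Lemma~\ref{local}(i),
\[ f(y+y')+f(y-y')=2f(y)+2f(y') \]
on a neighbourhood of $(t_0,t_0k_2)$. Take successive differences of this identity in the directions $(h_1,h_1)$, $(h_2,-h_2)$ and $(h_3,0)$. We obtain Fr\'echet's equation $\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}f=0$ near $t_0$, for small $h_j$.

Thus $b(h_1,h_2)=\Delta_{h_1}\Delta_{h_2}f(y)$ does not depend on $y$ near $t_0$. It is symmetric, bounded and locally additive, so it extends to a bounded real bilinear form. The function $f(y)-\frac12b(y,y)$ has vanishing second differences, and so it is affine near $t_0$. Hence $f$ is locally a continuous real polynomial of degree at most two. Since $G$ is connected, a single polynomial serves on all of $G$. Since $f(\lambda y)=|\lambda|^2f(y)$, there is a bounded hermitian form $\Lambda_w$ on $\tilde A$ with
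\[ \Lambda_w(t,t)=q(tw^{1/2})=\ell_t(twt^*),\qquad t\in G. \]

A hermitian form is determined by its diagonal on an open set. So $\Lambda_w$ is additive and positively homogeneous in $w$. Using the ball $\|t-1\|<1$, we also get $\|\Lambda_w\|\le K\|w\|$ for a constant $K$. Extend $w\mapsto\Lambda_w$ linearly to $C$. For $m\in G(C)$ and $w\ge0$ we have
\[ \Lambda_w(tm,tm)=\ell_t(tmwm^*t^*)=\Lambda_{mwm^*}(t,t). \]
Polarising in $m$ and then in $t$, we obtain
\[ \Lambda_w(ym,y'm')=\Lambda_{mwm'^*}(y,y'),\qquad y,y'\in\tilde A,\ m,m'\in\tilde C. \]
Let $(w_\alpha)$ be an approximate unit of $C$, and put $\beta(x,x')=\lim_\alpha\Lambda_{w_\alpha}(x,x')$. For $x=yz$ and $x'=y'z'$ with $z,z'\in C$, this limit exists and equals $\Lambda_{zz'^*}(y,y')$. So $\beta$ is defined on all of $E$ and has the required properties.
\end{proof}

\begin{pr}\label{linear}
There is a positive linear functional $\omega\le\rho$ on $A$ such that $q(x)=\omega(xx^*)$ for all $t\in G$ and $x\in tC$.
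\end{pr}

\begin{proof}
The linear span $I_0$ of $EE^*$ is a dense ideal of $I$. It contains an approximate unit of $I$ consisting of elements $e=\sum_j\xi_j\xi_j^*$ with $\xi_j\in E$. By \eqref{balanced},
\[ \beta(ex,x')=\sum_j\beta(\xi_j,x'x^*\xi_j). \]
Passing to the limit, we see that
\[ \ell\Bigl(\sum x_ix_i'^*\Bigr)=\sum\beta(x_i,x_i') \]
is a well defined hermitian linear map on $I_0$. We have to prove that it is positive and bounded.

Let $H=\her((a-s)_+)$, where $a\in I_+$ and $s>0$. There is an element $m=\sum x_ix_i'^*\in\Ped(I)\subset I_0$ acting as a unit on $H$. So $\ell(w)=\sum\beta(wx_i,x_i')$ is bounded on $H$. By Lemmas~\ref{small}(ii) and~\ref{local}(ii), $0\le\ell(b)\le\rho(b)$ for each positive $b\in S(C)\cap H$. Applying this to the roots of $b$, we get
\[ 0\le\ell(\supp b)\le d_\rho(b). \]
Now let $y\in H_+$ and $s'>0$. Apply Lemma~\ref{vitali} to $(y-s')_+$, with $\psi$ the absolute value of $\ell|_H$. It shows that $\ell(\chi_{(s',\infty)}(y))$ is a limit of sums $\sum\ell(\supp b_j)$ over orthogonal small positive elements $b_j\in R_{s'}(y)$. By \eqref{pack},
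\begin{equation}\label{dom}
0\le\ell(\chi_{(s',\infty)}(y))\le\mu_y[s',\infty).
\end{equation}
Integration gives $0\le\ell(y)\le\rho(y)$. Thus $\ell|_H$ is positive and has norm at most $\|\rho\|$.

Choose an approximate unit $(e)$ of $I$ consisting of elements of the form $(a-s)_+$. Since $\beta$ is bounded, $\ell(y)=\lim\ell(eye)$ for $y\in I_0$. So $\ell$ extends to a positive linear functional on $I$. Let $\omega$ be its norm preserving extension to $A$. For $y\in A_+$ and $s'>0$, the number $\omega(\chi_{(s',\infty)}(y))$ is the supremum of $\omega(\supp b)$ over positive $b\in R_{s'}(y)\cap I$. Hence the proof of \eqref{dom} applies again and yields $\omega\le\rho$.
\end{proof}

\begin{cor}\label{nolinear}
If $\rho$ dominates no nonzero positive linear functional, then
\begin{equation}\label{loctrace}
\rho(xx^*)=\rho(x^*x)\qquad\text{for all }x\in(C+k_2C)\cup\bigcup_{t\in G}tC.
\end{equation}
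\end{cor}

\begin{proof}
By Proposition~\ref{linear}, $q$ vanishes on each $tC$. Taking $t=1$, we get $\rho=\tau$ on $C$. Taking $t=1+\zeta k_2$ with $\zeta\in\mathbb C$, we see that $\ell_1$ vanishes on $k_iCk_j^*$ for $i,j\le2$. So $q$ vanishes on $C+k_2C$.
\end{proof}

The tracial part can be extended as well. For this a 2-frame is enough.

\begin{pr}\label{tracial}
Let $C$ be a corner of a 2-frame $(c,k_1,k_2)$, and let $\rho$ be a positive quasi-linear functional satisfying \eqref{loctrace}. If $\rho$ dominates no nonzero 2-quasitrace, then $\rho$ vanishes on the positive elements of $S(C)$.
\end{pr}

\begin{proof}
The sets in \eqref{loctrace} are closed right $C$-modules, so $\mu_{xx^*}=\mu_{x^*x}$ for their elements $x$. Suppose that $a\precsim b$ in $C$ and $\eps>0$. Then $(a-\eps)_+=x^*x$ with $x\in C\cap R_s(b)$ for some $s>0$. By \eqref{pack}, $d_\rho((a-\eps)_+)\le d_\rho(b)$. So $d_\rho$ is monotone for $\precsim$ on $C_+$.

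For $a,b\in C_+$ and $s>0$ put $x=(a-s)_+^{1/2}+k_2(b-s)_+^{1/2}$. Then $xx^*\in R_s(a+k_2bk_2^*)$, and so
\[ d_\rho((a-s)_++(b-s)_+)=d_\rho(xx^*)\le d_\rho(a+k_2bk_2^*)=d_\rho(a)+d_\rho(b). \]
Letting $s\to0$, we see that $d_\rho$ is subadditive on $C_+$. By Theorem~\ref{BH} it extends to a dimension function $d$ on $C$. For $a\in M_\infty(A)_+$ put
\[ \nu(a)=\sup\{d(b):b\in M_\infty(C)_+,\ b\precsim a\}. \]
This function is monotone, is superadditive on direct sums, and satisfies \eqref{lsc}. If $b\precsim a_1\oplus a_2$ and $\eps>0$, then $(b-\eps)_+=b_1+b_2$ with positive $b_i\precsim a_i$. As $C$ is hereditary, $b_i\in M_\infty(C)$. Hence $\nu$ is a dimension function on $A$.

By Lemma~\ref{small}(ii) and \eqref{loctrace}, $\nu=d_\rho$ on the positive elements of $S(C)$. If $b\in M_\infty(C)_+$ and $b\precsim a\in A_+$, then $(b-\eps)_+$ is equivalent to an element of $\her(a)\cap I(C)$. Therefore Lemma~\ref{vitali} and \eqref{pack} give
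\[ \nu((a-s)_+)\le\mu_a[s,\infty),\qquad a\in A_+,\ s>0. \]
So $\nu$ is bounded on $A_+$, and the corresponding 2-quasitrace is dominated by $\rho$. It follows that $\nu=0$ on $A_+$.
\end{proof}

\section{Functionals vanishing on small elements}

On a commutative algebra, a nonzero quasi-state can vanish on all functions with small support. We show that this cannot happen in the absence of characters.

\begin{theo}\label{vanish}
Let $A$ be a \Ca{} without characters, and let $\mathcal C$ be a family of hereditary subalgebras generating $A$ as a closed ideal. Let $\rho$ be a positive quasi-linear functional that vanishes on the positive elements of $S=\bigcup_{C\in\mathcal C}S(C)$. Then $\rho=0$.
\end{theo}

These assumptions are in force throughout the section. As in Lemma~\ref{small}(iii), $R\cap S$ spans a dense subspace of every closed right ideal $R$.

\begin{lem}\label{graph}
Let $e\in A$ be a positive contraction acting as a unit on a hereditary subalgebra $H$. Let $y\in A$ satisfy $ey=0$ and $y=ym$ for some $m\in\Ped(H)$. Then
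\[ \rho(uu_yeu_y^*u^*)=\rho(ueu^*)\qquad\text{for all }u\in U. \]
\end{lem}

\begin{proof}
Let $Y=\{z\in\overline{AH}:ez=0\}$. The product of any two elements of $Y$ is zero. Call $z\in A$ \emph{elementary} if $z^*\in R_r(b)$ for some $r>0$ and some positive $b\in S\cap H$. This property survives multiplication by $\tilde A$ on the left. By Corollary~\ref{iwasawa}, applied in $H$, it also survives multiplication by $G(H)$ on the right.

Let $z\in Y$ be elementary. There is a positive contraction $b'\in S\cap H$ with $zb'=z$. Then $e-b'$ annihilates $z$ on both sides, so it commutes with $u_z$. As $\rho$ vanishes on all conjugates of $b'$ by elements of $U$, \eqref{plateau} gives
\begin{equation}\label{step}
\rho(uu_zeu_z^*u^*)=\rho(u(e-b')u^*)=\rho(ueu^*),\qquad u\in U.
\end{equation}

The elementary elements of $H$ span a dense two-sided ideal of $H$, and this ideal contains $m$. Hence $y$ is a finite sum of elementary elements of $Y$. Dividing each summand into many equal parts, we can pass from $0$ to $y$ in $Y$ by finitely many steps $x\to x'$ such that $x'-x$ is elementary and $\|x\|\|x'-x\|<1$. For such a step put
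\[ z=(1+xx^*)^{-1/2}(x'-x)(1+x^*x')^{-1}(1+x^*x)^{1/2}. \]
Since $1+x^*x'$ has invertible positive real part, it lies in $G(H)$. So $z$ is an elementary element of $Y$. We claim that
\[ u_{x'}eu_{x'}^*=u_xu_zeu_z^*u_x^*. \]
Indeed, represent $A$ faithfully on a Hilbert space. Let $L_1$ be the essential subspace of $H$ and let $L_2=\ker e$. The space $L_1\oplus L_2$ reduces all the operators involved, and the unitaries act trivially on its complement. On $L_1\oplus L_2$ the operator $u_xeu_x^*$ is the projection onto the graph of $x:L_1\to L_2$. For $\xi\in L_1$,
\[ u_x^*(\xi,x'\xi)=\bigl((1+x^*x)^{-1/2}(1+x^*x')\xi,\ (1+xx^*)^{-1/2}(x'-x)\xi\bigr). \]
So $u_x^*$ maps the graph of $x'$ onto the graph of $z$, which proves the claim. It remains to apply \eqref{step} at each step, with $uu_x$ in place of $u$.
\end{proof}

Put $\N=\{x\in A:\rho(xx^*)=0\}$. The next lemma is our substitute for continuity.

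\begin{lem}\label{null}
The set $\N$ is norm closed, and $G\N\tilde A\subset\N$.
\end{lem}

\begin{proof}
For a closed right ideal $R$ define
\[ \gamma(R)=\inf\{\rho(a):a\in A,\ 0\le a\le1,\ ax=x\text{ for all }x\in R\}, \]
where $\inf\emptyset=\infty$. We show that $\gamma$ is invariant under $G$.

Let $a$ be admissible for $R$, and let $t\in1+A$ with $\|t-1\|<\eta$. Choose $0<r_0<r_1<s<r_2<r_3<1$. Then $R\subset R_{r_3}(a)$. Take $h,y$ from Lemma~\ref{factor} and put $u=\exp h$. Let $e$ be the piecewise linear function of $a$ that rises from $0$ at $r_1$ to $1$ at $s$. Then $uu_yeu_y^*u^*$ is admissible for $tR$. Lemma~\ref{graph} applies with $H=\her((a-s)_+)$. Since $ueu^*\in R_{r_0}(a)$, we get
\[ \gamma(tR)\le\rho(ueu^*)\le\mu_a[r_0,\infty)\le\rho(a)/r_0. \]
The constant $\eta$ is absolute, so we may let $r_0\to1$. Thus $\gamma(tR)\le\gamma(R)$, and invariance under $G$ follows by iteration.

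Let $\N_0$ be the union of all $R$ with $\gamma(R)=0$. For $a=xx^*$ and $r>0$, \eqref{plateau} gives
\[ \mu_a(r,\infty)\le\gamma(R_r(a))\le\mu_a[r,\infty). \]
If $x\in\N$, then all $R_r(xx^*)$ lie in $\N_0$, and so $x\in\overline{\N_0}$. Conversely, if $x\in\overline{\N_0}$, then Lemma~\ref{near} and the invariance of $\gamma$ give $\gamma(R_r(xx^*))=0$ for all $r$. So $\N=\overline{\N_0}$, and both assertions follow.
\end{proof}

For a closed right ideal $R$ we put $R^\perp=\{k\in A:k^*R=0\}$. We write $\langle R^\perp\rangle$ for the closed two-sided ideal generated by $R^\perp$.

\begin{lem}\label{room}
Let $J\subset\N$ be a closed two-sided ideal, and let $R$ be a closed right ideal with $R\subset J+\langle R^\perp\rangle$. Then $R\subset\N$.
\end{lem}

\begin{proof}
Let $R_0\subset R\cap\N$ be a right ideal, and let $k\in R^\perp\cap S$ and $z\in R$. For $x\in R_0$ we have $\rho(xx^*+kk^*)=0$ by \eqref{orth}. So $R_0+kA\subset\N$ by Lemma~\ref{null}. The element $zk^*$ has square zero and annihilates $R_0$. Hence for $\lambda>0$,
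\[ R_0+(\lambda^{-1}k+zk^*k)A=(1+\lambda zk^*)(R_0+kA)\subset\N. \]
Letting $\lambda\to\infty$, we see that $R_0+zk^*kA$ is again a right ideal contained in $R\cap\N$.

Start with $R_0=R\cap J$ and repeat this step. Since $R^\perp\cap S$ spans a dense subspace of $R^\perp$, we find that $\N$ contains the closed span of $RJ$ and $R\langle R^\perp\rangle$. By the assumption, this span is $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanish}]
Since $\N$ is closed, there is a maximal closed two-sided ideal $J\subset\N$. Suppose that $J\ne A$. Then $A/J$ has an irreducible representation of dimension at least two. A suitable 2-frame therefore provides $w\in A\setminus J$ with $w^2=0$. Let $J'$ be the closed ideal generated by $J$ and $w$. We shall reach a contradiction by showing that $J'\subset\N$.

Let $a\in J'$ be a positive contraction and let $\eps>0$. Approximating $a$ modulo $J$ by a finite sum $\sum x_iwy_i$, we find $K$ such that
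\[ \|\pi(a)\|\le\eps/2+K\|\pi(w)\| \]
for every representation $\pi$ vanishing on $J$. Choose $\lambda>(2K/\eps)^2$ and put $b=a+\lambda w^*w$.

Let $s\ge\eps$. We claim that $\pi(b)\ne s1$ for every irreducible $\pi$ vanishing on $J$. Suppose that $\pi(b)=s1$. Since $\pi(w)$ has nonzero kernel, $s\le\|\pi(a)\|\le1$. Also $\lambda\|\pi(w)\|^2\le s\le1$. Hence $s\le\|\pi(a)\|<\eps$, which is impossible.

For $0<\delta<\eps/2$ let $Q_\delta$ be the closed right ideal generated by the elements $f(b)$ with $f\in C_0(s-\delta,s+\delta)$. The ideals $J+\langle Q_\delta^\perp\rangle$ increase as $\delta\to0$. An irreducible representation vanishing on all of them would send $b$ to $s1$. So their union is dense, and it contains $\Ped(A)$. Some function of $b$ lies in $\Ped(A)$ and acts as a left unit on every $Q_\delta$. Hence $Q_\delta\subset J+\langle Q_\delta^\perp\rangle$ for small $\delta$. By Lemma~\ref{room}, $\mu_b$ vanishes on a neighbourhood of $s$.

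Thus $\mu_b[\eps,\infty)=0$, and $R_\eps(b)\subset\N$. Let $g$ be the piecewise linear function of $b$ that rises from $0$ at $\eps$ to $1$ at $2\eps$. Then $ga^{1/2}\in\N$, and
\[ \|(1-g)a^{1/2}\|^2\le\|(1-g)b(1-g)\|\le2\eps. \]
As $\eps$ was arbitrary, $a^{1/2}\in\N$. So $\rho(a)=0$, and $J'\subset\N$.
\end{proof}

\section{Quasi-states, quasitraces and measures on projections}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\rho$ be a positive quasi-linear functional on $A$. The cone of positive linear functionals and the cone of 2-quasitraces are both closed under bounded pointwise limits. By Zorn's lemma, there is a maximal positive linear functional $\omega\le\rho$. Likewise, there is a 2-quasitrace $\tau\le\rho-\omega$ that is maximal for the pointwise order. The positive quasi-linear functional $\rho_0=\rho-\omega-\tau$ dominates no nonzero element of either cone.

By Corollary~\ref{nolinear} and Proposition~\ref{tracial}, $\rho_0$ vanishes on the positive elements of $S(C)$ for every corner $C$ of a 3-frame. These corners generate $A$ as a closed ideal. Theorem~\ref{vanish} gives $\rho_0=0$, so $\rho=\omega+\tau$.

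If $A$ is exact, then so is $\tilde A$. By Haagerup's theorem \cite{Haag}, every 2-quasitrace on a unital exact \Ca{} is linear. Hence $\tau$ is linear.
\end{proof}

\begin{cor}
Let $A$ be a \Ca{} with no irreducible representation of dimension one or two.
\begin{enumerate}
\item Every quasi-state on $A$ is monotone, norm continuous, and linear on all commutative subalgebras.
\item All quasi-states on $A$ are linear if and only if all 2-quasitraces on $A$ are linear.
\item If $A$ is stable, or unital and properly infinite, then all quasi-states on $A$ are linear.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (i) and (ii) follow from Theorems~\ref{main} and~\ref{BH}. The algebras in (iii) have no nonzero bounded 2-quasitraces.
\end{proof}

An unpublished example of Kirchberg shows that a quasitrace need not be a 2-quasitrace. Such examples require characters.

\begin{theo}
Let $A$ be a \Ca{} without characters. Every positive tracial quasi-linear functional on $A$, and in particular every quasitrace, is a 2-quasitrace.
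\end{theo}

\begin{proof}
Subtract a maximal 2-quasitrace, as above. The remainder is tracial, so it satisfies \eqref{loctrace} for every corner of a 2-frame. These corners generate $A$ as a closed ideal. By Proposition~\ref{tracial} and Theorem~\ref{vanish}, the remainder is zero.
\end{proof}

We conclude by returning to the original setting of Gleason's theorem, the quantum logic of projections.

\begin{theo}
Let $A$ be a unital \Ca{} of real rank zero with no irreducible representation of dimension one or two. Every finitely additive probability measure $m$ on the projections of $A$ is the restriction of the sum of a positive linear functional and a 2-quasitrace. If $A$ is exact or properly infinite, then $m$ extends to a state.
\end{theo}

\begin{proof}
It suffices to extend $m$ to a quasi-state. For self-adjoint $a$ and open $V\subset\mathbb R$, let $\nu_a(V)$ be the supremum of $m(p)$ over the projections $p\in A$ such that $p\le\chi_K(a)$ for some compact $K\subset V$. By Brown's interpolation theorem \cite{Brown}, for every compact $K\subset V$ there are a compact $K'\subset V$ and a projection $p\in A$ with $\chi_K(a)\le p\le\chi_{K'}(a)$. It follows that $\nu_a$ is countably additive on disjoint open sets.

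The function $r\mapsto\nu_a((r,\infty))$ is decreasing and right continuous. So it equals $\mu(r,\infty)$ for a compactly supported probability measure $\mu$. Let $\alpha<\alpha''<\alpha'<\beta'<\beta''<\beta$. Choose projections $p,q\in A$ with
\[ \chi_{[\alpha',\infty)}(a)\le p\le\chi_{(\alpha'',\infty)}(a),\qquad
\chi_{[\beta'',\infty)}(a)\le q\le\chi_{(\beta',\infty)}(a). \]
Then $\chi_{[\alpha',\beta']}(a)\le p-q\le\chi_{[\alpha'',\beta'']}(a)$. Letting $\alpha'\to\alpha$ and $\beta'\to\beta$, we get
\[ \nu_a((\alpha,\beta))=\lim\bigl(m(p)-m(q)\bigr)=\mu(\alpha,\beta). \]
Thus $\nu_a$ is the restriction of $\mu$ to the open sets. By its definition, $\nu_{f(a)}(V)=\nu_a(f^{-1}(V))$ for every continuous real $f$. Hence $\rho(a)=\int\lambda\,d\mu(\lambda)$ defines a quasi-state, and $\rho$ extends $m$.
\end{proof}

The first assertion of the last theorem applies in particular to all AW$^*$-algebras without direct summands of Types $I_1$ and $I_2$, including those of Type $II_1$. So Gleason's theorem holds for such an algebra exactly when its 2-quasitraces are linear.

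\end{document}
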